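\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline\partial_b}
\newcommand{\dbs}{\overline\partial_b^*}
\newcommand{\pc}{\mathcal P}
\newcommand{\ec}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\RE}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Embeddability and the CR Paneitz operator]{Embeddability of CR Three-Manifolds:\\ the Paneitz operator and the Kohn--Nirenberg regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth strictly pseudoconvex CR manifold of dimension three is locally embeddable at a point if and only if its CR Paneitz operator is nonnegative on the functions supported near that point. We also prove that a compact one is globally embeddable if and only if this operator is nonnegative. No curvature assumption is made. Both results come from comparing the variational eigenvalues of the Kohn Laplacian with those of a regularization of Kohn--Nirenberg type.
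\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A CR structure on a three-manifold is spanned locally by one complex vector field. It is \emph{locally embeddable} at a point $p$ if this field annihilates two smooth functions near $p$ whose differentials are linearly independent. These CR functions identify a neighborhood of $p$ with a real hypersurface in $\C^2$. Lewy \cite{Lewy56} asked whether every strictly pseudoconvex structure is of this kind. Nirenberg \cite{Nirenberg74} found a counterexample, and Jacobowitz and Treves \cite{JT82} showed that counterexamples are dense. This is in contrast with dimensions seven and higher \cite{Kuranishi82, Akahori87}. There remains the problem of deciding which three-dimensional structures are locally embeddable. No condition on the Taylor series at $p$ can decide it, since every structure agrees with an embeddable one to infinite order at $p$. The classical sufficient conditions are real analyticity and the existence of a transverse symmetry (see \cite{Jacobowitz87}).

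A compact strictly pseudoconvex three-manifold is \emph{embeddable} if it has a smooth CR embedding into some $\C^N$. This holds if and only if $\db$ has closed range in $L^2$ \cite{BdM75, Burns79, Kohn86}, and it fails for many small perturbations of the sphere \cite{BE90, Lempert92}. Chanillo, Chiu, and Yang \cite{CCY12} related the question to the CR Paneitz operator $P$, a CR covariant differential operator of order four. They proved embeddability under two hypotheses: $P\ge0$, and positivity of the CR Yamabe constant. Takeuchi \cite{Takeuchi20} proved that $P\geq0$ on every compact embeddable manifold. Infinitely many negative eigenvalues of $P$ have since been found on Rossi's non-embeddable spheres \cite{Takeuchi24} and on certain non-embeddable tori \cite{HT25}. These works leave open whether $P\ge0$ alone implies embeddability, and they do not treat the local problem. Here we show that the sign of $P$ decides both problems.

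Write $\pc(u)=\langle Pu,u\rangle$. This form does not depend on the choice of contact form. For an open set $U$, let $m(U)\in\{0,1,\dots,\infty\}$ be the supremum of the dimensions of the subspaces of $C^\infty_c(U)$ on which $\pc$ is negative definite. We begin with the local problem (see Proposition~\ref{prop:nec} and Theorem~\ref{thm:suff} in Section~\ref{sec:emb}):

\begin{thm}\label{thm:local}
Let $M$ be a smooth strictly pseudoconvex CR manifold of dimension three and let $p\in M$. The following are equivalent.
\begin{enumerate}
\item $M$ is locally embeddable at $p$.
\item Near $p$ there are two CR functions of class $C^2$ with linearly independent differentials.
\item There is a neighborhood $U$ of $p$ such that $\pc(u)\ge0$ for all $u\in C_c^\infty(U)$.
\item There is a neighborhood $U$ of $p$ such that $m(U)<\infty$.
\end{enumerate}
\end{thm}

The global counterpart removes the Yamabe hypothesis from \cite{CCY12}. In it, the implication (1)$\Rightarrow$(2) is Takeuchi's theorem.

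\begin{thm}\label{thm:global}
Let $M$ be a compact smooth strictly pseudoconvex CR manifold of dimension three. The following are equivalent.
\begin{enumerate}
\item $M$ is embeddable.
\item $\pc(u)\geq0$ for all $u\in C^\infty(M)$.
\item $m(M)<\infty$.
\end{enumerate}
In particular, if $M$ is not embeddable, then $\pc$ is negative definite on subspaces of arbitrarily large dimension.
\end{thm}

Our method resembles work of Fu, Qiu, and Zhu \cite{FQZ19} (see also \cite{FZ19}). They add the Kohn--Nirenberg term $t\|\nabla u\|^2$ \cite{KN65} to the quadratic form of the $\ov\partial$-Neumann Laplacian and estimate it on the trial spaces of the min-max principle. On pseudoconvex domains of finite type, they find that the eigenvalues move by $O(t)$. We use such a comparison in the opposite direction. The regularized Kohn Laplacian has discrete spectrum on any relatively compact set, so a stability estimate that is uniform in the eigenvalue index forces the unregularized eigenvalues to tend to infinity. The Bochner formula of \cite{CCY12} shows that $\pc\geq0$ is just such an estimate. The horizontal gradient term of that formula, which is not needed when the curvature is positive, plays the part of the Kohn--Nirenberg term.

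For the local problem the comparison yields only an inequality for compactly supported functions. By duality we obtain from it closed sections of the canonical bundle, and their quotients are the required CR functions. The role of such sections in the local problem was studied by Jacobowitz \cite{Jacobowitz87}. We also use the peak functions of Boutet de Monvel \cite{BdM75} and a regularity theorem of Kohn \cite{Kohn85}. Local embedding under a hypothesis of closed range type appears in work of Hsiao and Marinescu \cite{HM17}.

The last result concerns limits of CR structures. Epstein \cite{Epstein12} proved that the embeddable deformations of a compact CR three-manifold form a closed set in the $C^\infty$-topology. We weaken the topology and allow the manifold to be open.

\begin{thm}\label{thm:limit}
Let $\theta$ be a contact form on a three-manifold $M$. Let $J$ and $J_j$, $j\geq1$, be smooth CR structures on $\ker\theta$ with positive Levi forms, and assume that $J_j\to J$ in $W^{1,2}_{\rm loc}$. Suppose that each $(M,J_j)$ is CR diffeomorphic to an open subset of a compact embeddable strictly pseudoconvex manifold. Then $(M,J)$ is locally embeddable at every point. If $M$ is compact, then $(M,J)$ is embeddable.
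\end{thm}

Section~\ref{sec:prelim} sets up the Paneitz form and the regularized Kohn Laplacian. The eigenvalue comparison is carried out in Section~\ref{sec:reg}. Theorems~\ref{thm:local} and~\ref{thm:global} are proved in Section~\ref{sec:emb}, and Theorem~\ref{thm:limit} in Section~\ref{sec:deform}. The letters $c$ and $C$ stand for positive constants whose values may change from line to line.

\section{Preliminary}\label{sec:prelim}

Let $M$ be a smooth strictly pseudoconvex CR three-manifold without boundary. Let $H$ be its contact distribution and $J$ the complex structure on $H$. Fix a contact form $\theta$ with positive Levi form and let $T$ be its Reeb field. We orient $M$ by $dV=\theta\wedge d\theta$ and take all $L^2$-norms with respect to $dV$.

Choose a local frame $Z_1$ of $T^{1,0}M$ such that the coframe $(\theta^1,\theta^{\bar1},\theta)$ dual to $(Z_1,Z_{\bar1},T)$ satisfies $d\theta=i\theta^1\wedge\theta^{\bar1}$. The Tanaka--Webster connection form $\omega$, the torsion $A_{11}=\ov{A_{\bar1\bar1}}$, and the scalar curvature $R$ satisfy
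\[
d\theta^1=\theta^1\wedge\omega+A_{\bar1\bar1}\,\theta\wedge\theta^{\bar1},\qquad d\omega\equiv R\,\theta^1\wedge\theta^{\bar1}\mod\theta .
\]
Subscripts $1,\bar1,0$ denote covariant derivatives, taken from left to right. We identify a $(0,1)$-form $f\theta^{\bar1}$ with its coefficient $f$. Then
\[
\db u=u_{\bar1},\qquad \dbs f=-f_1,\qquad \Box_b=\dbs\db,\qquad |\nabla_bf|^2=|f_1|^2+|f_{\bar1}|^2 .
\]
For a function $u$ and a $(0,1)$-form $f$, one has the commutation relations
\begin{equation}\label{eq:comm}
u_{1\bar1}-u_{\bar11}=iu_0,\qquad u_{0\bar1}-u_{\bar10}=A_{\bar1\bar1}u_1,\qquad f_{1\bar1}-f_{\bar11}=if_0-Rf
\end{equation}
(see \cite{Lee88}). The CR Paneitz operator is
\[
Pu=\big(u_{1\bar1\bar1}-iA_{\bar1\bar1}u_1\big)_1 .
\]
It is real and formally self-adjoint \cite{GL88}. Hence $\pc(u+iu')=\pc(u)+\pc(u')$ for real $u$ and $u'$.

We need two expressions for $\pc$. The first is the integrated Bochner formula of \cite{CCY12}, and the second is a variant of a formula in \cite{Takeuchi20}. Both are derived here so that the signs can be checked. For a three-form $\eta=h\,dV$, we write $\eta^2/dV$ for $h^2\,dV$.

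\begin{prop}\label{prop:id}
Let $u\in C^\infty_c(M)$ and $f=\db u$. Then
\begin{equation}\label{eq:bochner}
\pc(u)=3\|\dbs f\|^2-\|\nabla_bf\|^2-\int_MR|f|^2\,dV .
\end{equation}
If $u$ is real and $\alpha$ is any compactly supported real one-form of class $C^1$ with $\alpha|_H=-du\circ J$, then
\begin{equation}\label{eq:hel}
4\pc(u)=\int_M\frac{(\theta\wedge d\alpha)^2}{\theta\wedge d\theta}-\int_M\alpha\wedge d\alpha .
\end{equation}
The right-hand side of \eqref{eq:hel} is unchanged when $\theta$ is multiplied by a positive $C^1$ function.
\end{prop}

\begin{proof}
By \eqref{eq:comm},
\[
u_{1\bar1\bar1}-iA_{\bar1\bar1}u_1=f_{1\bar1}+if_0=2f_{1\bar1}-f_{\bar11}+Rf .
\]
Integration by parts gives
\begin{equation}\label{eq:p1}
\pc(u)=-\int_M(f_{1\bar1}+if_0)\bar f\,dV=2\|f_1\|^2-\|f_{\bar1}\|^2-\int_MR|f|^2\,dV,
\end{equation}
which is \eqref{eq:bochner}.

Now let $u$ be real. Put $\beta=f\theta^{\bar1}+if_1\theta$ and
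\[
\alpha_u=2i\beta-i\,du=-iu_1\theta^1+iu_{\bar1}\theta^{\bar1}-(u_{1\bar1}+u_{\bar11})\theta .
\]
The form $\alpha_u$ is real and restricts to $-du\circ J$ on $H$. The structure equations give
\[
d\beta=\theta\wedge\big((f_0-if_{1\bar1})\theta^{\bar1}+(A_{11}f-if_{11})\theta^1\big).
\]
Thus $\theta\wedge d\alpha_u=0$. Since $\theta^1\wedge\theta\wedge\theta^{\bar1}=i\,dV$, we also have $\bar\beta\wedge d\beta=(f_{1\bar1}+if_0)\bar f\,dV$. By Stokes' theorem and \eqref{eq:p1},
\[
\int_M\alpha_u\wedge d\alpha_u=4\int_M\bar\beta\wedge d\beta=-4\pc(u).
\]
A form $\alpha$ as in the statement equals $\alpha_u+h\theta$ with $h\in C^1_c(M)$. Then $\theta\wedge d\alpha=h\,dV$ and
\[
\int_M\alpha\wedge d\alpha=\int_M\alpha_u\wedge d\alpha_u+2\int_Mh\,\theta\wedge d\alpha_u+\|h\|^2=-4\pc(u)+\|h\|^2 .
\]
This proves \eqref{eq:hel}. The last assertion follows from $a\theta\wedge d(a\theta)=a^2\,\theta\wedge d\theta$.
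\end{proof}

Let $U$ be a nonempty relatively compact open subset of $M$. We allow $U=M$ when $M$ is compact. On the space of exact forms
\[
\ec(U)=\{\db u\mid u\in C_c^\infty(U)\}
\]
consider the quadratic form of the Kohn Laplacian and its regularization,
\[
Q(f)=\|\dbs f\|^2,\qquad Q^t(f)=Q(f)+t\|\nabla_bf\|^2,\quad t>0 .
\]
This is the regularization of \cite{KN65}, with the horizontal gradient in place of the full one. Define the variational eigenvalues
\[
\lambda_k(U)=\inf_{\substack{L\subset\ec(U)\\ \dim L=k}}\ \sup_{f\in L\setminus\{0\}}\frac{Q(f)}{\|f\|^2},\qquad
\lambda^t_k(U)=\inf_{\substack{L\subset\ec(U)\\ \dim L=k}}\ \sup_{f\in L\setminus\{0\}}\frac{Q^t(f)}{\|f\|^2}.
\]
Let $\nu_k(U)$ be defined in the same way from $\|\nabla_bf\|^2$, with $L$ ranging over subspaces of all smooth $(0,1)$-forms compactly supported in $U$. The next statement is the analogue of \cite[Proposition~2.1]{FQZ19}.

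\begin{prop}\label{prop:kn}
For all $k\geq1$ and $t>0$,
\begin{equation}\label{eq:kn}
\lambda_k(U)\le\lambda_k^t(U)\qquad\text{and}\qquad t\,\nu_k(U)\le\lambda_k^t(U).
\end{equation}
Moreover, $\nu_k(U)\to\infty$ as $k\to\infty$.
\end{prop}

\begin{proof}
The inequalities hold because $Q^t(f)$ dominates both $Q(f)$ and $t\|\nabla_bf\|^2$. Since $H$ is a contact distribution, we have the subelliptic estimate
\[
\|f\|_{1/2}\le C(\|\nabla_bf\|+\|f\|)
\]
for smooth forms supported in $U$ (see \cite{FK72}). By Rellich's lemma, the operator associated with the closure of $\|\nabla_bf\|^2$ has compact resolvent. Its eigenvalues are the numbers $\nu_k(U)$.
\end{proof}

The Kohn Laplacian is not hypoelliptic in dimension three, but the following substitute is available. It is due to Kohn \cite{Kohn85}. We include a proof because we need a purely local version.

\begin{lem}\label{lem:reg}
If $v\in L^2(U)$ and $\Box_bv\in C^\infty(U)$, then $\db v$ is smooth on $U$. If $v_j\to0$ in $L^2(U)$ and $\Box_bv_j\to0$ in $C^\infty(U)$, then $\db v_j\to0$ in $C^\infty(U)$.
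\end{lem}

\begin{proof}
Work in a coordinate patch and write $X=Z_{\bar1}$. Then $f=\db v=Xv$, and $X^*f$ is smooth. It suffices to show that $f$ belongs microlocally to every Sobolev space $W^s$ at every nonzero covector $\gamma$. This is clear unless $\gamma$ is a multiple of $\theta$, since $X^*$ is elliptic elsewhere.

Let $\gamma$ be a multiple of $\theta$. The principal symbol $\sigma$ of $[X^*,X]$ is real, and $\sigma(\gamma)\neq0$ by strict pseudoconvexity. Put $y=v$ if $\sigma(\gamma)>0$ and $y=f$ if $\sigma(\gamma)<0$. We show that if $y\in W^s$ at $\gamma$, then $y\in W^{s+1/2}$ at $\gamma$. Iteration then proves the first assertion.

Choose a pseudodifferential operator $B$ of order $s$ with compactly supported kernel, elliptic at $\gamma$, and microsupported in a cone on which $y\in W^s$ and $|\sigma|\geq c|\xi|$. Let $B_\eps$ be $B$ followed by a Friedrichs mollifier, and set $w=B_\eps y$. The operators $B_\eps$ and their iterated commutators with $X$ and $X^*$ form bounded families of order $s$ with microsupport in this cone. They therefore map $y$ to bounded subsets of $L^2$. By G{\aa}rding's inequality,
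\begin{equation}\label{eq:garding}
\pm\big(\|Xw\|^2-\|X^*w\|^2\big)=\pm\langle[X^*,X]w,w\rangle\ge c\|w\|_{1/2}^2-C
\end{equation}
uniformly in $\eps$, where $\pm$ is the sign of $\sigma(\gamma)$.

If $\sigma(\gamma)<0$, then $X^*w=B_\eps X^*f+[X^*,B_\eps]f$ is bounded in $L^2$. So $\|w\|_{1/2}\le C$ by \eqref{eq:garding}. If $\sigma(\gamma)>0$, write
\[
X^*Xw=B_\eps X^*Xv+X^*[X,B_\eps]v+X[X^*,B_\eps]v+\big[[X^*,B_\eps],X\big]v .
\]
Pairing with $w$ gives $\|Xw\|^2\le C(1+\|Xw\|+\|X^*w\|)$. By \eqref{eq:garding}, $\|X^*w\|^2\le\|Xw\|^2+C$. Hence $\|Xw\|$ is bounded, and then so is $\|w\|_{1/2}$. In both cases we let $\eps\to0$ and obtain $By\in W^{1/2}$.

The second assertion follows from the closed graph theorem, applied to $\db$ on the Fr\'echet space $\{v\in L^2(U)\mid\Box_bv\in C^\infty(U)\}$.
\end{proof}

\section{Spectral stability under the regularization}\label{sec:reg}

We now compare $\lambda_k^t(U)$ with $\lambda_k(U)$. The first step is to note that the bottom of the spectrum cannot be an isolated zero.

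\begin{lem}\label{lem:gap}
If $\lambda_k(U)>0$ for some $k$, then $\lambda_1(U)>0$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the closure of $\ec(U)$ in $L^2$. The form $Q$ is densely defined and closable in $\mathcal H$. For $f$ in the domain of its closure, $Q(f)=\|\dbs f\|^2$, where $\dbs f$ is taken in the sense of distributions on $M$. Let $S$ be the associated nonnegative self-adjoint operator. Since $\ec(U)$ is a form core, the $\lambda_j(U)$ are the min-max values of $S$ (see \cite[\S4.5]{Davies95}). Thus the spectral subspace of $S$ for $[0,\lambda_k(U))$ has dimension less than $k$.

If $\lambda_1(U)=0$, it follows that $0$ is an eigenvalue of $S$. An eigenform $f\in\mathcal H$ satisfies $\dbs f=0$ and is therefore orthogonal to $\ec(U)$. Hence $f=0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:stab}
Let $U$ be a relatively compact open subset of $M$ with $m=m(U)<\infty$, and let $\kappa=\sup_U(-R)$. Then, for all $k\ge1$ and $t>0$,
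\begin{equation}\label{eq:stab}
\lambda_k^t(U)\le(1+3t)\lambda_{k+m}(U)+t\kappa
\end{equation}
and
\begin{equation}\label{eq:growth}
\lambda_{k+m}(U)\geq\tfrac13\big(\nu_k(U)-\kappa\big).
\end{equation}
Furthermore, $\lambda_1(U)>0$, and
\begin{equation}\label{eq:main}
\|\db u\|\le\lambda_1(U)^{-1/2}\,\|\Box_bu\|,\qquad u\in C_c^\infty(U).
\end{equation}
\end{thm}

\begin{proof}
Let $N\subset C_c^\infty(U)$ be an $m$-dimensional subspace on which $\pc$ is negative definite, and put
\[
W=\{u\in C_c^\infty(U)\mid\langle Pu,u'\rangle=0\text{ for all }u'\in N\}.
\]
This space has codimension $m$. We have $\pc\geq0$ on $W$, for otherwise $N$ could be enlarged. The image $\db W$ has codimension at most $m$ in $\ec(U)$, and \eqref{eq:bochner} gives
\[
Q^t(f)\le(1+3t)Q(f)+t\kappa\|f\|^2,\qquad f\in\db W .
\]
Let $L\subset\ec(U)$ have dimension $k+m$. Then $L\cap\db W$ contains a $k$-dimensional subspace. Using it as a trial space for $Q^t$, we get
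\[
\lambda_k^t(U)\le(1+3t)\sup_{f\in L\setminus\{0\}}\frac{Q(f)}{\|f\|^2}+t\kappa .
\]
The infimum over $L$ gives \eqref{eq:stab}. Combine \eqref{eq:stab} with \eqref{eq:kn}, divide by $t$, and let $t\to\infty$. This gives \eqref{eq:growth}.

By Proposition~\ref{prop:kn}, $\lambda_k(U)\to\infty$, so $\lambda_1(U)>0$ by Lemma~\ref{lem:gap}. Inequality \eqref{eq:main} restates the definition of $\lambda_1(U)$.
\end{proof}

\begin{remark}\label{rem:stab}
When $m(U)=0$, the estimate \eqref{eq:stab} reads
\[
0\le\lambda_k^t(U)-\lambda_k(U)\le t\big(3\lambda_k(U)+\kappa\big).
\]
This is the counterpart of the quantitative estimate in \cite[Theorem~1.1]{FQZ19}. Conversely, suppose that $\lambda_k^t(U)-\lambda_k(U)\le C(\lambda_k(U)+1)$ for one $t>0$ and all $k$. Then $\lambda_k(U)\to\infty$ by Proposition~\ref{prop:kn}, and hence $\lambda_1(U)>0$. The results of the next section therefore show that embeddability, local or global, is also equivalent to this form of spectral stability.
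\end{remark}

\section{Local and global embeddability}\label{sec:emb}

We first prove that local embeddability implies local nonnegativity of $\pc$. For smooth embeddings this can be deduced from \cite{Takeuchi20}. The argument below follows the idea of that paper, which is to integrate $(dd^c\tilde u)^2$ over a filling for a harmonic extension $\tilde u$. Formula \eqref{eq:hel} lets us use the Euclidean harmonic extension and work with $C^2$ data. Here $d^c=i(\ov\partial-\partial)$.

\begin{prop}\label{prop:nec}
Suppose that near $p$ there are two CR functions of class $C^2$ with linearly independent differentials. Then $\pc\geq0$ on $C_c^\infty(U)$ for some neighborhood $U$ of $p$.
\end{prop}

\begin{proof}
Let $D=\{\rho<0\}$ be a bounded strictly pseudoconvex domain in $\C^2$ with a $C^2$ defining function. For a real function $\tilde u\in C^2(\ov D)$, put
\[
I(\rho,\tilde u)=\int_{\partial D}\frac{(d^c\rho\wedge dd^c\tilde u)^2}{d^c\rho\wedge dd^c\rho}-\int_{\partial D}d^c\tilde u\wedge dd^c\tilde u ,
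\]
where all forms are restricted to $\partial D$. The boundary orientation is the one given by $d^c\rho\wedge dd^c\rho$. We claim that $I(\rho,\tilde u)\geq0$.

Assume first that $\rho$ and $\tilde u$ are smooth. By \eqref{eq:hel}, $I(\rho,\tilde u)$ is four times the Paneitz form of $\tilde u|_{\partial D}$. We may thus replace $\tilde u$ by the harmonic function with the same boundary values. The complex Hessian of $\tilde u$ then has trace zero, so its determinant is nonpositive. By Stokes' theorem,
\[
\int_{\partial D}d^c\tilde u\wedge dd^c\tilde u=\int_D(dd^c\tilde u)^2\le0 .
\]
This proves the claim for smooth data. The general case follows by approximation, since $I$ is continuous under $C^2$ convergence of $\rho$ and $\tilde u$.

The two CR functions define a $C^2$ embedding $F$ of a neighborhood of $p$ onto a hypersurface $\{\rho_0=0\}\subset\C^2$, and we may assume $F(p)=0$. Since $F$ is CR, $F^*d^c\rho_0=a\theta$ with a nowhere vanishing $C^1$ function $a$. Changing the sign of $\rho_0$ if necessary, we have $a>0$. Then $F^*dd^c\rho_0=a\,d\theta$ on $H$, so $\{\rho_0<0\}$ is strictly pseudoconvex at $0$. After a holomorphic change of coordinates and a change of defining function, $\rho_0$ has positive definite real Hessian near $0$.

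For small $\eps$, a regularized maximum $\rho$ of $\rho_0$ and $|z|^2-\eps^2$ defines a bounded strictly convex domain $D$, and $\rho=\rho_0$ near $0$. Choose a neighborhood $U$ of $p$ such that $\rho=\rho_0$ near $F(U)$. Given a real $u\in C_c^\infty(U)$, choose $\tilde u\in C^2(\ov D)$ that vanishes near $\partial D\setminus F(U)$ and satisfies $\tilde u\circ F=u$ on $U$. Formula \eqref{eq:hel} with $\alpha=F^*d^c\tilde u$ gives $4\pc(u)=I(\rho,\tilde u)\geq0$. Since $P$ is real, complex $u$ are covered as well.
\end{proof}

For the converse we dualize \eqref{eq:main}.

\begin{lem}\label{lem:solve}
Assume $\lambda_1(U)>0$. For every $(0,1)$-form $g\in L^2(U)$, there is $v\in L^2(U)$ such that
\[
\Box_bv=\dbs g\ \text{ on }U,\qquad\|v\|\le\lambda_1(U)^{-1/2}\|g\| .
\]
Furthermore, let $g_j$ be smooth forms with $g_j\to0$ in $L^2(U)$ and $\dbs g_j\to0$ in $C^\infty(U)$. Then there are smooth forms $\psi_j$ on $U$ such that $\dbs\psi_j=0$ and $\psi_j-g_j\to0$ in $C^\infty(U)$.
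\end{lem}

\begin{proof}
By \eqref{eq:main}, which uses only $\lambda_1(U)>0$, the functional $\Box_bu\mapsto\langle\db u,g\rangle$ is well defined on $\Box_bC_c^\infty(U)$. Its norm is at most $\lambda_1(U)^{-1/2}\|g\|$. The Riesz representation theorem gives $v\in L^2(U)$, with the same bound, such that $\langle\Box_bu,v\rangle=\langle\db u,g\rangle$ for all $u\in C^\infty_c(U)$. This proves the first assertion.

Let $v_j$ correspond to $g_j$ and put $\psi_j=g_j-\db v_j$. Then $\dbs\psi_j=0$. We have $v_j\to0$ in $L^2(U)$ and $\Box_bv_j=\dbs g_j\to0$ in $C^\infty(U)$. By Lemma~\ref{lem:reg}, the forms $\db v_j$ are smooth and tend to $0$ in $C^\infty(U)$.
\end{proof}

\begin{thm}\label{thm:suff}
Let $U$ be a relatively compact open subset of $M$ with $\lambda_1(U)>0$. Then $M$ is locally embeddable at every point of $U$. If $U=M$ is compact, then $\db$ has closed range in $L^2$.
\end{thm}

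\begin{proof}
Fix $p\in U$. Near $p$ write $\db=X=Z_{\bar1}$ and $\dbs=X^*=-Z_1+b$, with a smooth function $b$. Choose real coordinates $x=(x_1,x_2,x_3)$ centered at $p$ with $Xx_1\neq0$. The surface $\{x_1=0\}$ is noncharacteristic for $X$ and $X^*$. Hence the Cauchy problems for these operators can be solved in formal power series. By Borel's lemma, there are smooth functions $z_1$, $z_2$, $a$ near $p$ such that $Xz_1$, $Xz_2$, and $X^*a$ vanish to infinite order at $p$, and whose Taylor series restrict on $\{x_1=0\}$ to $x_2$, $x_3$, and $1$ respectively.

The differentials $dz_1(p)$ and $dz_2(p)$ are independent and annihilate $X$, so they span the same space as $\theta$ and $\theta^1$. Therefore $F=(z_1,z_2)$ embeds a neighborhood of $p$ as a hypersurface in $\C^2$. The CR structure induced by $F$ agrees with the given one to infinite order at $p$. In particular, the hypersurface is strictly pseudoconvex at $F(p)=0$. Composing $F$ with the Levi polynomial of a strictly plurisubharmonic defining function, taken with the appropriate sign, we obtain a smooth function $\phi$ such that
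\[
\phi(p)=0,\qquad\RE\phi\geq c|x|^2\ \text{ near }p,
\]
and $X\phi$ vanishes to infinite order at $p$.

Let $\chi\in C_c^\infty(U)$ be supported in this neighborhood and equal to $1$ near $p$. Put $z_0=1$. For $\tau\geq1$ and $l=0,1,2$, define the $(0,1)$-forms
\[
g^l_\tau=\chi\,a\,\ov{z_l\,e^{-\tau\phi}}\ \theta^{\bar1}.
\]
For any function $G$ we have $X^*(a\ov G)=(X^*a)\ov G-a\,\ov{XG}$. Hence $\dbs g_\tau^l=(r_l+\tau r_l')e^{-\tau\bar\phi}$, where $r_l$ and $r'_l$ do not depend on $\tau$ and vanish to infinite order at $p$. It follows that every derivative of $\dbs g_\tau^l$ is $O(\tau^{-N})$ for every $N$. Since $z_1$ and $z_2$ are $O(|x|)$ and $M$ has dimension three,
\[
\|g_\tau^0\|=O(\tau^{-3/4}),\qquad\|\tau g^l_\tau\|=O(\tau^{-1/4}),\quad l=1,2 .
\]
Apply Lemma~\ref{lem:solve} to $g^0_\tau$, $\tau g^1_\tau$, and $\tau g^2_\tau$ as $\tau\to\infty$ through the integers. We obtain smooth solutions $\psi^l_\tau$ of $X^*\psi=0$ such that
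\[
\psi^0_\tau-g_\tau^0\to0\quad\text{and}\quad\tau(\psi^l_\tau-g_\tau^l)\to0,\quad l=1,2,
\]
in $C^\infty(U)$. At the point $p$ their coefficients satisfy
\[
\psi^0_\tau=1+o(1),\qquad d\psi_\tau^0=O(\tau),\qquad\psi^l_\tau=o(\tau^{-1}),\qquad d\psi_\tau^l=d\bar z_l+o(1)
\]
for $l=1,2$. For large $\tau$, the functions $w_l=\ov{\psi_\tau^l/\psi^0_\tau}$ are thus smooth near $p$, and $dw_l(p)=dz_l(p)+o(1)$. The quotient of two solutions of $Z_1\psi=b\psi$ is annihilated by $Z_1$. Hence $w_1$ and $w_2$ are CR functions, and their differentials at $p$ are independent when $\tau$ is large. This proves local embeddability.

Now let $U=M$ be compact and let $u\in C^\infty(M)$. Apply Lemma~\ref{lem:solve} to $g=\db u$. The form $\psi=\db(u-v)$ is smooth by Lemma~\ref{lem:reg}, and $\dbs\psi=0$. Hence $\|\psi\|^2=\langle u-v,\dbs\psi\rangle=0$. So $u-v\in\ker\db$, and the distance from $u$ to $\ker\db$ is at most $\lambda_1(M)^{-1/2}\|\db u\|$. By Friedrichs' lemma, smooth functions are dense in the domain of $\db$ in the graph norm. The same bound therefore holds on the whole domain, and the range of $\db$ is closed.
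\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The implications (1)$\Rightarrow$(2) and (3)$\Rightarrow$(4) are trivial, and (2)$\Rightarrow$(3) is Proposition~\ref{prop:nec}. Assume (4). Shrinking $U$ does not increase $m(U)$, so we may take $U$ relatively compact. Then $\lambda_1(U)>0$ by Theorem~\ref{thm:stab}, and (1) follows from Theorem~\ref{thm:suff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The implication (1)$\Rightarrow$(2) is the main theorem of \cite{Takeuchi20}, and (2)$\Rightarrow$(3) is trivial. Assume (3). By Theorems~\ref{thm:stab} and~\ref{thm:suff}, $\db$ has closed range in $L^2$. A compact strictly pseudoconvex CR three-manifold with this property is embeddable \cite{BdM75, Burns79, Kohn86}.
\end{proof}

\begin{remark}
Takeuchi \cite{Takeuchi24} proved that on any compact strictly pseudoconvex three-manifold, $P$ is essentially self-adjoint and its spectrum away from $0$ consists of isolated eigenvalues of finite multiplicity. With this result, Theorem~\ref{thm:global} says that $P$ has no negative eigenvalue if $M$ is embeddable, and infinitely many if it is not.
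\end{remark}

\begin{remark}
The two criteria are different conditions. Rossi's spheres are real analytic, so $\pc$ is nonnegative on the functions supported in any sufficiently small open set. They are not embeddable, so $m(M)=\infty$.
\end{remark}

\section{Embeddability under perturbation of the CR structure}\label{sec:deform}

Closedness of the range of $\db$ does not obviously pass to limits, because eigenvalues of $\Box_b$ may tend to zero along a sequence of embeddable structures. The inequality $\pc\geq0$ can instead be tested on one function at a time.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\pc_j$ and $\pc$ be the Paneitz forms of $J_j$ and $J$, and fix a real $u\in C_c^\infty(M)$. Extend $u$ by zero to the compact embeddable manifold that contains $(M,J_j)$. By Takeuchi's theorem and the independence of the Paneitz form from the contact form, $\pc_j(u)\geq0$.

Let $\pi\colon TM\to\ker\theta$ be the projection along the Reeb field, and put
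\[
\alpha_j=-du\circ J_j\circ\pi,\qquad\alpha=-du\circ J\circ\pi .
\]
These forms are supported in the support of $u$, and $\alpha_j\to\alpha$ in $W^{1,2}$. Both integrals in \eqref{eq:hel} are continuous under this convergence. Hence $\pc(u)=\lim\pc_j(u)\geq0$. Since $P$ is real, $\pc\geq0$ on all of $C_c^\infty(M)$. The conclusions now follow from Theorems~\ref{thm:local} and~\ref{thm:global}.
\end{proof}

\begin{remark}
It would not be enough to assume that each $J_j$ is locally embeddable, since real analytic structures are locally dense. On the other hand, suppose that $J$ fails to be locally embeddable at $p$, and let $U$ be any neighborhood of $p$. Theorem~\ref{thm:limit} shows that no structure sufficiently close to $J$ in $W^{1,2}(U)$ can be realized on an open subset of a compact embeddable strictly pseudoconvex manifold.
\end{remark}

\end{document}
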